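\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}

\def\bbF{\mathbb{F}}\def\Qp{\mathbb{Q}_p}\def\Zp{\mathbb{Z}_p}
\def\cO{\mathcal{O}}\def\cH{\mathcal{H}}\def\cK{\mathcal{K}}\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}\def\cR{\mathcal{R}}\def\cD{\mathcal{D}}\def\cJ{\mathcal{J}}\def\cT{\mathcal{T}}
\def\fm{\mathfrak{m}}\def\fp{\mathfrak{p}}\def\fn{\mathfrak{n}}\def\fu{\mathfrak{u}}\def\fX{\mathfrak{X}}
\def\hG{\widehat{\mathbf{G}}}\def\hB{\widehat{\mathcal{B}}}
\def\rb{\overline{\rho}}\def\Rss{R^{\rm ss}}\def\Xtri{X_{\rm tri}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\unr}{unr}\DeclareMathOperator{\id}{id}

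\newtheorem{counter}[subsubsection]{$\!\!$}
\newenvironment{Pt}{\begin{counter}\rm}{\end{counter}}
\newenvironment{Def}{\begin{counter}{\bf Definition.}}{\end{counter}}
\newenvironment{Lem}{\begin{counter}{\bf Lemma.}}{\end{counter}}
\newenvironment{Prop}{\begin{counter}{\bf Proposition.}}{\end{counter}}
\newenvironment{Th}{\begin{counter}{\bf Theorem.}}{\end{counter}}
\newenvironment{Proof}{{\flushleft\bf Proof :}}{\hfill$\square$\vspace{4mm}}

\title{\textbf{Mod $p$ automorphic forms\\ and dual equivariant $K$-theory:\\ the case of $GL_n(\Qp)$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p>n+1$ and let $\pi$ be the representation of $GL_n(\Qp)$ on a Hecke eigenspace of mod $p$ automorphic forms for a definite unitary group, at minimal level and under a Taylor-Wiles hypothesis. We show that the Iwahori-Hecke module of $\pi$ is dual to a fibre of the equivariant $K$-theory of the flag variety of the Langlands dual group, and therefore has dimension $n!$. This holds for a dense open set of Fontaine-Laffaille representations of weights $0,\dots,n-1$, on which every central character of the Hecke algebra occurs, including the supersingular ones.
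\end{abstract}

\tableofcontents

\section{Introduction}

Let $G=GL_n(\Qp)$, let $K=GL_n(\Zp)$ and let $I\subset K$ be the standard Iwahori subgroup, with Hecke algebra $\cH$. Let $\hG$ be the Langlands dual group and $\hB$ its flag variety. In characteristic zero, Kazhdan-Lusztig \cite{KL87} and Ginzburg \cite{CG97} make $\cH$ act on $K^{\hG}(\hB)$, and the fibres of this module over the center of $\cH$ underlie the local Langlands correspondence for representations with $I$-fixed vectors.

\vskip5pt

In characteristic $p$ and for $n=2$, Pépin and Schmidt \cite{PS19} realized the supersingular modules in the same way. They then proved that the resulting family interpolates the Hecke modules of Breuil's semisimple correspondence for $GL_2(\Qp)$ \cite{PS20a,PS20b}. For $n>2$ no mod $p$ correspondence is known, but there are candidates for it, namely the representations $\pi(\overline r)$ of $G$ cut out in spaces of mod $p$ automorphic forms by global Galois representations $\overline r$. One would like to know whether their Hecke modules come from the dual group. The results for general $n$ closest to this question concern central characters. Schmidt \cite{S26} relates generic parts of the center of the pro-$p$ Iwahori-Hecke algebra to semisimple Galois representations, and Lee \cite{Le24} computes the Hecke eigenvalues of generic Serre weights in $\pi(\overline r)$.

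\vskip5pt

The purpose of this article is to determine the whole module $\pi(\overline r)^I$, for every $n$. Let $\cK$ be the $\cH$-lattice in $K^{\hG}(\hB)$ generated by the structure sheaf, and $\cK_\theta$ its fibre at a mod $p$ central character $\theta$. On the Galois side, a Fontaine-Laffaille representation $\rb$ of weights $0,\dots,n-1$ is given by an invertible matrix. We call $\rb$ \emph{cyclic of parameter $\theta$} if this matrix is equivalent, in the sense of \ref{cyclic}, to the companion matrix defined by $\theta$. The condition is open and dense. It holds for the reductions of all ordinary crystalline representations of these weights, and every supersingular $\theta$ is the parameter of an irreducible cyclic $\rb$.

\vskip5pt

\noindent{\bf Theorem.} {\it Let $n\geq2$ and $p>n+1$. Let $\overline r$ be automorphic of minimal level and with big image, as in \ref{global}, and suppose that its restriction $\rb$ to the chosen place above $p$ is cyclic of parameter $\theta$. Put $\pi=\pi(\overline r)$.
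\begin{enumerate}
\item The dual of $\pi^I$ is isomorphic to $\cK_\theta$ as an $\cH$-module. In particular $\pi^I$ depends only on $\rb$, it has dimension $n!$, and every simple module with central character $\theta$ is a subquotient of it.
\item Every nonzero $\cH$-submodule of $\pi^I$ contains a vector generating the Steinberg weight of $K$.
\item Each of the $2^{n-1}$ Serre weights with an $I$-fixed vector occurs exactly once in the $K$-socle of $\pi$. No other constituent of $\ind_I^K1$ occurs there.
\end{enumerate}}

Part 2 is an analogue, at the prime $p$ itself, of the form of Ihara's lemma conjectured in \cite{CHT08} at places away from $p$ (for that case see \cite{Y25}). The theorem follows from a freeness statement: \emph{the semistable lifting ring of $\rb$ of weights $0,\dots,n-1$ is a complete intersection with reduced special fibre, and the patched module of the Steinberg representation is free of rank one over it}, once the patching variables are adjoined (\ref{model} and \ref{free}). The expectation that the Steinberg type corresponds to a structure sheaf comes from the categorical conjectures of \cite{H23,EGH22}. The lifting ring is in general singular and reducible, even after inverting $p$, so that the usual freeness argument of Diamond \cite{D97} does not apply.

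\vskip5pt

We first compute the lifting ring by means of strongly divisible modules, as Breuil and Mézard did for $n=2$ \cite{BM02}. It is a cone over its crystalline locus, cut out modulo $p$ by $n-1$ explicit equations. We then prove freeness at sufficiently general points of characteristic zero, using the patched eigenvariety of Breuil-Hellmann-Schraen \cite{BHS17a,BHS17b}. To go further we exploit the self-duality of the patched module. This idea is due to Manning \cite{M21,M24}, who combines it with computations of class groups. Here we use it to define a double cover, which we extend by a purity argument and trivialize by contracting the cone. Finally, Herzig's change of weight operators \cite{He11} turn out to be the determinants linking the special fibre to certain unions of its components, and this controls the other Serre weights.

\vskip5pt

We do not treat fields other than $\Qp$, non-minimal levels, non-cyclic $\rb$, or the regular components of the pro-$p$ Iwahori-Hecke algebra.

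\vskip5pt

{\it Notation:} Throughout, $n\geq2$ and $p>n+1$. The coefficient field $E/\Qp$ is finite and sufficiently large, with integers $\cO$, uniformizer $\varpi$ and residue field $\bbF$. The functor $D_{\rm st}$ is covariant, and the weights of a representation are the jumps of its Hodge filtration. We write $\id$ for the identity character of $\Qp^\times$, $\unr(z)$ for the unramified character sending $p$ to $z$, and $\epsilon=\id\cdot\unr(p^{-1})$. We put $\Sigma=\{1,\dots,n-1\}$. MCM means maximal Cohen-Macaulay or zero.

\section{The Iwahori-Hecke algebra and dual equivariant $K$-theory}

\subsection{The center and the module $\cK$}

\begin{Pt}\label{center}
Let $\cH=\End_G(\ind_I^G\cO)$, where $\ind$ is compact induction. It acts on the right on the $I$-invariants of any representation. It has the basis $T_w$, for $w\in W=e^{\mathbb Z^n}\rtimes W_0$ with $W_0=\mathfrak S_n$. By \cite{V06}, its center $Z$ has an $\cO$-basis indexed by the $W_0$-orbits $\Omega\subset\mathbb Z^n$, of the form
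$$\zeta_\Omega=\sum_{\mu\in\Omega}T_{e^\mu}+\text{(terms of smaller length)},$$
and $Z$ maps isomorphically onto the spherical Hecke algebra. Let $(-1)^{i-1}a_{n-i}\in Z$ correspond to the double coset of $\diag(p,\dots,p,1,\dots,1)$, with $i$ entries $p$. Thus $a_n=-1$ and $Z=\cO[a_0^{\pm1},a_1,\dots,a_{n-1}]$. The Hecke polynomial is
\begin{equation}\label{poly}
X^n-\sum_{i=1}^np^{i(i-1)/2}a_{n-i}X^{n-i}.
\end{equation}
A character $\theta:Z\to\bbF$ is \emph{supersingular} if it kills $a_1,\dots,a_{n-1}$. For $i\in\Sigma$ and $J\subset\Sigma$ we put
$$t_i=a_i^2-a_{i-1}a_{i+1},\qquad t_J=\prod_{i\in J}t_i.$$
\end{Pt}

\begin{Pt}
The Poincaré polynomial of $W_0$ at $p$ is a unit of $\cO$. Hence the character $T_s\mapsto-1$ of the finite Hecke algebra defines an idempotent $e\in\cH$. We set
$$\cK=\cH e,\qquad\cK_\theta=\cK\otimes_{Z,\theta}\bbF.$$
Then $\cK[1/p]$ is the antispherical module. It is faithful, and it is isomorphic to $K^{\hG}(\hB)\otimes E$ with its action by Demazure-Lusztig operators, normalized so that $e$ corresponds to the structure sheaf \cite[chap. 7]{CG97}. For $n=2$, the fibre $\cK_\theta$ is the module $K^{\hG}(\hB)_\theta$ of \cite{PS19}.
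\end{Pt}

\begin{Lem}\label{rank}
The $Z$-module $\cK$ is free of rank $n!$. Every simple $\cH$-module with central character $\theta$ is a subquotient of $\cK_\theta$.
\end{Lem}
\begin{Proof}
Let $W^+$ be the set of those $x\in W$ which are shortest in $xW_0$, that is, such that $x^{-1}$ carries the base alcove into the dominant chamber. The $T_xe$ for $x\in W^+$ form an $\cO$-basis of $\cK$, and $T_{xw}e=\pm T_xe$ for $w\in W_0$. The dominant chamber is tiled by the dominant translates of the fundamental box. So each $x\in W^+$ is uniquely $x_0e^{-\lambda}$, with $\lambda$ dominant and $x_0$ in a fixed subset of $n!$ elements. If $x_0e^{-\mu}\in W^+$, its length is $\ell(x_0)+\sum_{i<j}(\mu_i-\mu_j)$. For $\mu\in W_0\lambda$ this equals $\ell(x_0)+\ell(e^\lambda)$ only when $\mu=\lambda$. Hence $\zeta_{-W_0\lambda}T_{x_0}e$ is $T_xe$ plus shorter terms, and the $T_{x_0}e$ form a $Z$-basis.

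After completion at $\ker\theta$, the algebra $\cH$ is semiperfect and still acts faithfully on $\cK$. Every primitive idempotent therefore acts nontrivially on $\cK_\theta$, by Nakayama's lemma.
\end{Proof}

\begin{Pt}\label{U}
Let $T\subset G$ be the diagonal torus, $T_0=T\cap K$, and $N_0$ the group of upper unitriangular matrices in $K$. For $t\in T$ with $tN_0t^{-1}\subset N_0$, let $U_t=\sum_{y\in N_0/tN_0t^{-1}}yt$ act on $N_0$-fixed vectors. On $I$-fixed vectors, the $U_t$ and their inverses generate the Bernstein subalgebra of $\cH[1/p]$, which is free over $Z[1/p]$. Its characters are the
$$\chi_z=\big(\unr(z_1),\unr(z_2/p),\dots,\unr(z_n/p^{n-1})\big),$$
where $z=(z_1,\dots,z_n)$ is an ordering of the roots of (\ref{poly}). We call $z$ \emph{admissible} if $z_i\neq pz_j$ for all $i<j$. For example, the ordering by increasing valuation is admissible, and the Steinberg representation of $G$ has $z=(1,p,\dots,p^{n-1})$.
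\end{Pt}

\begin{Lem}\label{kato}
Let $z$ be admissible. Let $\widehat\cH$ be the completion of $\cH[1/p]$ at the central character of $z$, and $e_z\in\widehat\cH$ the idempotent cutting out the generalized eigenspace of $\chi_z$. Then $e_z\widehat\cH\simeq(e\widehat\cH)^m$ for some $m\geq1$.
\end{Lem}
\begin{Proof}
The ring $e\widehat\cH e$ is a completion of $Z[1/p]$, hence is local. So there is exactly one simple right module not killed by $e$, and $e\widehat\cH$ is its projective cover. A simple module not killed by $e_z$ is a quotient of the module induced from $\chi_z$. By Kato's cyclicity criterion \cite{K82}, applied to the sign character, this induced module is generated by its $e$-part when $z$ is admissible. So the projective module $e_z\widehat\cH$ has no other simple quotient.
\end{Proof}

\subsection{Recollections on Serre weights}

\begin{Pt}\label{weights}
Let $V=\ind_I^K\cO$ and $\St=eV$. The irreducible $\bbF$-representations of $K$ with an $I$-fixed vector are the weights $\sigma_J$ for $J\subset\Sigma$. The space $\sigma_J^I$ is a line, on which $T_{s_i}$ acts by $0$ if $i\in J$ and by $-1$ otherwise. In particular $\sigma_\emptyset=\St/\varpi$. Filtering the finite Hecke algebra by length, one sees that this character occurs in $(V/\varpi)^I$ with multiplicity
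$$d_J=\#\big\{w\in W_0:\ \{i:ws_i>w\}=J\big\}.$$
Taking $I$-invariants is left exact. Hence $\sigma_J$ occurs at least $d_J$ times in $V/\varpi$, and any subrepresentation $V'\subset V/\varpi$ has at least $\dim V'^I$ constituents of the form $\sigma_J$. If $W_L\subset W_0$ is generated by the $s_i$ with $i\in L$, then
\begin{equation}\label{count}
\sum_{J\cap L=\emptyset}d_J=n!/|W_L|.
\end{equation}
\end{Pt}

\begin{Pt}\label{change}
The $\cH$-module $(\ind_K^G\sigma_J)^I$ is generated by $\sigma_J^I$ \cite[\S3]{O15}. The center $Z/\varpi$ maps isomorphically onto $\End_G(\ind_K^G\sigma_J)$, compatibly with the mod $p$ Satake transform \cite{O14}. For $i\in J$, Herzig \cite[Prop. 6.7]{He11} gives maps in both directions between $\ind_K^G\sigma_{J\setminus\{i\}}$ and $\ind_K^G\sigma_J$ whose two composites are $t_i$. (Of the two linear numberings of the simple reflections, we use the one for which this holds.) By composition we obtain $G$-maps
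$$\alpha_J:\ind_K^G\sigma_\emptyset\to\ind_K^G\sigma_J,\qquad\beta_J:\ind_K^G\sigma_J\to\ind_K^G\sigma_\emptyset,\qquad\alpha_J\beta_J=t_J,\quad\beta_J\alpha_J=t_J.$$
\end{Pt}

\section{Semistable lifting rings}

In this section, rows and columns of $n\times n$ matrices are numbered from $0$ to $n-1$.

\subsection{Integral Weil-Deligne parameters}

\begin{Pt}
Let $\Delta=\diag(p^{n-1},\dots,p,1)$. To a matrix $\nu$ we attach the matrices
$$N_{ij}=p^{\max(i-j-1,0)}\nu_{ij},\qquad N'_{ij}=p^{\max(j-i+1,0)}\nu_{ij},$$
so that $N'=p\Delta N\Delta^{-1}$. Let $Y$ be the $\cO$-scheme of pairs $(g,\nu)\in GL_n\times M_n$ with
$$Ng=gN'.$$
With $\varphi=g\Delta$, its generic fibre is the scheme of pairs $(\varphi,N)$ such that $N\varphi=p\varphi N$.

Let $\cG$ be the smooth group scheme of pairs $(h,h')$ of invertible matrices with $h'=\Delta h\Delta^{-1}$. Its special fibre consists of the pairs formed by an upper and a lower triangular matrix with the same diagonal. It acts on $Y$ by $(g,N,N')\mapsto(hgh'^{-1},hNh^{-1},h'N'h'^{-1})$.

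For a point $a$ of $\Spec Z$, let $g_a$ be the companion matrix sending the basis vector $b_j$ to $b_{j+1}$ for $j<n-1$, and $b_{n-1}$ to $\sum_{i<n}a_ib_i$. Then $b_0$ is a cyclic vector for $g_a\Delta$, and the characteristic polynomial is (\ref{poly}). This is an integral form of Steinberg's section. Let $Y_0\subset Y$ be the closed subscheme where $g$ is a companion matrix.
\end{Pt}

\begin{Lem}\label{slice}
The action map $\cG\times Y_0\to Y$ is smooth along the special fibre.
\end{Lem}
\begin{Proof}
It is a base change of $\cG\times\Spec Z\to GL_n$, so we compute the differential of the latter at $(1,a)$. Varying $a$ gives any last column. Let $X$ be upper and $X'$ lower triangular, with the same diagonal, and with $X'_{n-1,j}=0$ for $j<n-1$. For $1\leq j\leq n-1$, the entry $(i,j-1)$ of $Xg_a-g_aX'$ is $X_{ij}-X'_{i-1,j-1}$, where $X'_{-1,j-1}=0$. These entries can be prescribed freely.
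\end{Proof}

\subsection{The special fibre}

\begin{Pt}\label{equations}
We now work on $Y_{0,\bbF}$. There $N'$ is strictly lower triangular, $N_{ij}=0$ for $i>j+1$, and the only other relation between $N$ and $N'$ is the equality of their subdiagonal entries $m_i=N_{i,i-1}=N'_{i,i-1}$. For $i\in\Sigma$ put
$$\nu_i=N'_{n-1,i-1},\qquad P_i=\sum_{j=i}^{n-1}a_j\nu_j,\qquad Q_i=\sum_{j=i}^{n-1}a_{j+1}\nu_j.$$
The first $n-1$ columns of the equation $Ng_a=g_aN'$ read
$$N_{ij}=N'_{i-1,j-1}+a_i\nu_j\qquad(j\geq1).$$
They give $N_{ij}=a_i\nu_j$ for $i\leq j$, and $N'_{i-1,j-1}=-a_i\nu_j$ for $i\geq j+2$. For $i=j+1$, together with $m_{n-1}=\nu_{n-1}$, they give $m_i=-Q_i$. The last column reads $\sum_{j<n}a_jN_{ij}=0$. For $i=0$ it determines $N_{00}$, and for $i\in\Sigma$ it is the vanishing of
\begin{equation}\label{f}
f_i=a_iP_i-a_{i-1}Q_i=\sum_{j=i}^{n-1}(a_ia_j-a_{i-1}a_{j+1})\nu_j.
\end{equation}
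Therefore
$$Y_{0,\bbF}=\Spec\ \bbF[a_0^{\pm1},a_1,\dots,a_{n-1},\nu_1,\dots,\nu_{n-1}]/(f_1,\dots,f_{n-1}).$$
The matrix of the linear system (\ref{f}) is triangular, with diagonal entries $t_1,\dots,t_{n-1}$.
\end{Pt}

\begin{Prop}\label{fibre}
The scheme $Y_{0,\bbF}$ is a reduced complete intersection of dimension $n$. For each of its generic points there is a subset $L\subset\Sigma$, its \emph{type}, such that at this point
$$i\in L\iff t_i=0\iff m_i\neq0.$$
The locus $\nu=0$ is an irreducible component, of type $\emptyset$.
\end{Prop}
\begin{Proof}
The monomials $a_{l-1}a_{l+1}/a_l^2$, for $l\in\Sigma$, are part of a basis of the lattice of monomials in $a_0,\dots,a_{n-1}$. Stratify $\Spec Z/\varpi$ by prescribing which $a_l$ vanish, and which of the $t_l$ with $a_{l-1}a_la_{l+1}\neq0$ vanish. Consider a stratum on which $c$ of these $t_l$ and $d$ of the $a_l$ vanish, the latter indices forming $s$ maximal intervals. It has codimension $c+d$.

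For each such interval $[i,j]$, the corresponding diagonal block of (\ref{f}) has the nonzero entry $-a_{i-1}a_{j+1}$. If $a_l\neq0$ and $a_{l-1}a_{l+1}=0$, then $t_l\neq0$. So the system has corank at most $c+d-s$, and the preimage of the stratum has dimension at most $n-s$. Hence $Y_{0,\bbF}$ is a complete intersection of dimension $n$, and the open set where all the $a_l$ are invertible is dense.

On this open set the $Q_i$ may replace the $\nu_i$ as coordinates. With $f_n=0$ we have
\begin{equation}\label{g}
f_{i+1}=a_{i+1}P_i-a_iQ_i,\qquad\text{whence}\qquad a_{i+1}f_i-a_if_{i+1}=t_iQ_i.
\end{equation}
So the equations become $t_iQ_i=0$ for $i\in\Sigma$. The $2n-2$ divisors $t_i=0$ and $Q_i=0$ are smooth and transversal, and the proposition follows.
\end{Proof}

\begin{Prop}\label{link}
Let $J\subset\Sigma$. In the local ring of $Y_{0,\bbF}$ at a point with $\nu=0$, and in any flat algebra over it, one has $\Ann(\Ann(t_J))=(t_J)$.
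\end{Prop}
\begin{Proof}
We modify the sequence $f$ as follows, for each maximal interval $[i,j]\subset J$. If $j=n-1$, we replace $f_i,\dots,f_j$ by $\nu_i,\dots,\nu_j$. If $j<n-1$, we replace $f_i,\dots,f_{j+1}$ by $\nu_i,\dots,\nu_{j-1},P_j,Q_j$. Distinct intervals affect distinct equations. Let $f'$ be the new sequence.

By (\ref{f}) and (\ref{g}) we have $f=Af'$ for a block triangular matrix $A$. Its diagonal blocks are $(1)$, $(t_l)$ and $\left(\begin{smallmatrix}a_j&-a_{j-1}\\a_{j+1}&-a_j\end{smallmatrix}\right)$, so that $\det A=\pm t_J$. In the ambient regular local ring, the ideal $(f')$ is proper and contains the regular sequence $f$ of the same length. So $f'$ is regular too. The linkage formulas for nested complete intersections \cite[\S2.3]{BH98} give $(f):\det A=(f')$ and $(f):(f')=(f,\det A)$, which is the claim.
\end{Proof}

\subsection{Recollections from integral $p$-adic Hodge theory}

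\begin{Pt}\label{breuil}
Let $S$ be the $p$-adic completion of the divided power algebra $\Zp\langle u\rangle$. It carries the Frobenius $\phi(u)=u^p$ and the derivation $\nabla=-u\,d/du$, and is filtered by the divided powers of $\xi=u-p$. For $k<p$ one has $S/\Fil^kS=\Zp[\xi]/\xi^k$, and $\phi_k=\phi/p^k$ is defined on $\Fil^kS$. We put $\Fil^kS=S$ for $k\leq0$, and $r=n-1$.

We use the following results. The torsion Breuil modules $(\cM,\Fil^r\cM,\phi_r,\nabla)$ form an abelian category. It has an exact, fully faithful functor $\mathbb T$ to torsion representations of ${\rm Gal}(\overline{\mathbb Q}_p/\Qp)$ which preserves elementary divisors \cite{Br98,C06}. In the limit, $\mathbb T$ identifies strongly divisible modules with lattices in semistable representations of weights in $[0,r]$ \cite{L08}. We take $\mathbb T$ covariant. For strongly divisible $\cM$, the $(\varphi,N)$-module $D_{\rm st}$ is the fibre of $\cM[1/p]$ at $u=0$, and the Jordan blocks of $\xi$ on $(\cM/\Fil^r\cM)[1/p]$ have sizes $r-h$, where $h$ runs through the weights \cite{Br97}.
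\end{Pt}

\begin{Pt}
Let $A$ be a finite $\cO$-algebra and $S_A=S\otimes_{\Zp}A$. A \emph{window} over $A$ is a pair $(\Gamma,C)\in GL_n(S_A)\times M_n(S_A)$ with $C_{ij}\in\Fil^{i-j-1}S_A$ and
\begin{equation}\label{window}
C\Gamma+\nabla(\Gamma)=\Gamma\,\Phi(C),\qquad\text{where }\Phi(C)_{ij}=\phi_{i-j-1}(C_{ij}).
\end{equation}
The name is borrowed from the theory of displays. A window defines a Breuil module with basis $b_0,\dots,b_{n-1}$ by
$$\Fil^r\cM=\bigoplus_j\Fil^jS_A\,b_j,\qquad\phi_r(sb_j)=\phi_j(s)\sum_i\Gamma_{ij}b_i,\qquad\nabla b_j=\sum_iC_{ij}b_i.$$
Indeed, the condition on $C_{ij}$ is Griffiths transversality, and (\ref{window}) is the commutation rule between $\nabla$ and $\phi_r$. Every Breuil module with a basis adapted to $\Fil^r$ in this way comes from a window. The changes of adapted basis are the $X\in GL_n(S_A)$ with $X_{ij}\in\Fil^{i-j}S_A$. By exactness, $\mathbb T(\cM)$ is free of rank $n$ over $A$, compatibly with base change.

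Evaluation at $u=0$ sends a window to the point of $Y(A)$ with $g=\Gamma(0)$, $N=C(0)$ and $N'=\Phi(C)(0)$. It maps the group of changes of basis onto $\cG(A)$.
\end{Pt}

For $g\in GL_n(\bbF)$, let $\rb_g$ be the representation attached to the window $(g,0)$. It is the Fontaine-Laffaille representation of weights $0,\dots,n-1$ whose divided Frobenius has matrix $g$.

\begin{Def}\label{cyclic}
A representation $\rb$ is \emph{cyclic of parameter} $\theta:Z\to\bbF$ if $\rb\simeq\rb_g$, where $g=hg_\theta h'^{-1}$ for some $(h,h')\in\cG(\bbF)$.
\end{Def}

By the proof of \ref{slice}, these matrices form a dense open subset of $GL_n$ over $\overline\bbF$. The lower right principal minors of $g$ are $\cG$-invariant, and equal $\pm\theta(a_i)$ for $g_\theta$. If none of them vanishes, which is the ordinary case, then $g$ is equivalent to the unique diagonal matrix with these minors. So $\rb_g$ is then cyclic. If $\theta$ is supersingular, then $g_\theta$ permutes the coordinate lines cyclically, and $\rb_{g_\theta}$ is irreducible.

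\subsection{The local model}

From now on $\rb=\rb_g$ is cyclic of parameter $\theta$. Let $R^\square$ be its universal lifting ring, and $\Rss$ the reduced $\cO$-flat quotient parametrizing semistable lifts of weights $0,\dots,n-1$ \cite{Ki08}. Let $R_0$ be the completed local ring of $Y_0$ at $(g_\theta,0)$. It is defined by $n^2$ equations in $n^2+n$ variables. So by \ref{fibre} it is an $\cO$-flat complete intersection with reduced special fibre, and in particular it is reduced.

\begin{Th}\label{model}
There is an isomorphism $\Rss[[x_1,\dots,x_c]]\simeq R_0[[y_1,\dots,y_d]]$, for some $c$ and $d$. At every point of characteristic zero, it identifies $D_{\rm st}$ with the pair $(\varphi,N)$ given by $Y_0$.
\end{Th}
\begin{Proof}
\emph{Step 1: evaluation at $u=0$ is formally smooth on windows lifting $(g,0)$.} Let $A'\to A$ be a small extension with kernel $\bbF\tau$. Take a window over $A$ and a lift to $Y(A')$ of its value at $0$. Lift the two matrices to $A'$ with these values at $0$. The error in (\ref{window}) is $\tau$ times a matrix whose entries are $\bbF$-linear combinations of the $\gamma_l=u^l/l!$ with $l\geq1$. Adding $\tau(\Gamma_1,C_1)$, with value zero at $u=0$, changes the error by
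$$\tau\big(\nabla(\Gamma_1)+C_1g-g\Phi(C_1)\big).$$
Since $\nabla\gamma_l=-l\gamma_l$, we can remove the terms with $p\nmid l$ by means of $\Gamma_1$.

Let $p\mid l$ and $k\leq n-2$. Expand $u^{l-1}/l!$ in powers of $\xi$. The coefficient of $\xi^j$ has valuation at least $l-1-v_p(l!)-j\geq p-2-j$. Let $q$ be the sum of the terms with $j<k$, and put $s=\gamma_l-uq$. Then $s\in\Fil^kS$, $s(0)=0$, and $s\equiv\gamma_l$ modulo $p$. Moreover $\phi(q)\in p^{p-2}S$ and $\phi(\gamma_l)\in p^lS$, so that $\phi_k(s)\equiv0$ modulo $p$. Using such elements as entries of $C_1$, we remove the remaining terms.

\emph{Step 2.} By full faithfulness, the lifts of $\rb$ coming from windows which lift $(g,0)$ correspond bijectively to the isomorphism classes of such windows endowed with a lift of the basis of $\rb$. This subfunctor of the lifting functor commutes with fibre products along surjections, because windows do and changes of basis lift. So it is represented by a quotient $R^{\rm w}$ of $R^\square$.

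Let $\mathcal Y$ be the groupoid quotient of the completion of $Y$ at $(g,0)$ by the formal group of $\cG$. By Step 1, $\Spf R^{\rm w}\to\mathcal Y$ is formally smooth. By \ref{slice}, after translation by a lift of $(h,h')$, so is $\Spf R_0\to\mathcal Y$. The fibre product is then represented by a power series ring over both $R^{\rm w}$ and $R_0$. In particular, $R^{\rm w}$ is reduced and $\cO$-flat.

\emph{Step 3.} It remains to show that $R^{\rm w}$ and $\Rss$ have the same points in the ring of integers $\cO'$ of any finite extension of $E$. A window over $\cO'$ is a strongly divisible module of weights $0,\dots,n-1$, by \ref{breuil}. Conversely, let $\cM$ be the strongly divisible module of an $\cO'$-point of $\Rss$. Its reduction is isomorphic to the module of $(g,0)$ by full faithfulness, so $\cM$ is free over $S_{\cO'}$. On the free $\cO'$-module $\cM/\Fil^r\cM$, the operator $\xi$ has Jordan blocks of sizes $1,\dots,n-1$ in both fibres. Hence all its powers have free cokernel, and
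$$\cM/\Fil^r\cM\simeq\bigoplus_j\cO'[\xi]/\xi^j.$$
Lifting the generators and completing them by an element of $\Fil^r\cM$, we obtain an adapted basis. Since changes of basis lift, we may assume that its window reduces to $(g,0)$.
\end{Proof}

In particular, at every point of $\Spec\Rss[1/p]$ the operator $\varphi$ has a cyclic vector. Its characteristic polynomial is (\ref{poly}), for elements $a_i\in\Rss$ lifting the $\theta(a_i)$.

\section{The patched module of the Steinberg representation}

\subsection{Patched modules}

\begin{Pt}
Let $R_\infty$ be a power series ring over $R^\square$, and $R=R_\infty\otimes_{R^\square}\Rss$. Let $M_\infty$ be an $R_\infty[G]$-module, finitely generated over $R_\infty[[K]]$ and projective as a compact $\cO[[K]]$-module. As in \cite{CEG16}, it defines an exact covariant functor $\sigma\mapsto M(\sigma)$, from representations of $K$ on finite $\cO$-modules to finite $R_\infty$-modules. It is functorial for $G$-maps between compact inductions. Thus $M(V)$ is a left $\cH$-module and $M(\St)=eM(V)$. If $\fm$ is the maximal ideal of $R_\infty$ and $\pi=(M_\infty/\fm)^\vee$, then
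$$(M(\sigma)/\fm)^\vee=\Hom_K(\sigma,\pi).$$

Let $\Pi$ be the space of $R_\infty$-analytic vectors in the Banach dual of $M_\infty$. The dual of its Jacquet module \cite{E06} is the space of sections of a coherent sheaf $\cJ$ on $(\Spf R_\infty)^{\rm rig}\times\Hom(T,\mathbb G_m)$, cf. \cite[\S3]{BHS17a}. We normalize it so that its completed stalk at $(x,\chi)$ is dual to the generalized eigenspace for $(x,\chi)$ of $R_\infty$ and the $U_t$ on $\Pi^{N_0}$. We put $\delta(\chi)=(\chi_i\epsilon^{1-i})_i$.

The trianguline variety $\Xtri$ of $\rb$ is a reduced rigid space of pairs $(\rho,\delta)$, equidimensional of dimension $n^2+n(n+1)/2$. On a Zariski open and dense subset, $\rho$ is trianguline of parameter $\delta$ \cite[\S2.2]{BHS17a}.
\end{Pt}

\begin{Pt}\label{axioms}
In this section and the next we assume the following properties. They are verified for unitary groups in the last section.
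\begin{itemize}
\item[(P1)] $M(V)$ is an MCM module over $R$, on which $a_i\in Z$ acts as $a_i\in R$. For each constituent $\sigma$ of $V/\varpi$, the module $M(\sigma)$ is MCM over $R/\varpi$.
\item[(P2)] $M(\St)\neq0$. On an irreducible component of $\Spec R$ where $N$ has generically Jordan blocks of sizes $n_1,\dots,n_s$, the rank of $M(\St)$ is at most $1$ and that of $M(V)$ is at most $n!/\prod n_i!$.
\item[(P3)] $M(\St)\simeq\Hom_R(M(\St),R)$.
\item[(P4)] The sheaf $\cJ$ is Cohen-Macaulay. The map $\chi\mapsto\delta(\chi)$ identifies its schematic support with a reduced union of irreducible components of the product of $\Xtri$ with an open polydisc.
\end{itemize}
\end{Pt}

\begin{Th}\label{free}
The $R$-module $M(\St)$ is free of rank one.
\end{Th}

The proof occupies the next three subsections. We write $M=M(\St)$, and $\langle\ ,\ \rangle$ for the pairing given by (P3).

\subsection{Freeness at good points}

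\begin{Pt}
Let $(D,\varphi,N,\Fil)$ be a filtered $(\varphi,N)$-module of weights $0,\dots,n-1$ such that $\varphi$ has a cyclic vector. An ordering $z$ of the eigenvalues determines a unique $\varphi$-stable flag $F_\bullet$. Let $D_\lambda$ be the generalized eigenspace of $\lambda$. If $z$ is admissible and $F_i\cap D_\lambda\neq0$, then $ND_\lambda\subset D_{\lambda/p}\subset F_i$. So $F_\bullet$ is then $N$-stable. Let $\fn$ and $\fu$ be the nilradicals of the stabilizers of $F_\bullet$ and $\Fil^\bullet$ in $\End(D)$.

We say that $D$ is \emph{good} if there is an admissible $z$ such that
\begin{itemize}
\item[(a)] $D=F_i\oplus\Fil^iD$ for all $i$;
\item[(b)] no nonzero $X\in\fn\oplus\fu$ satisfies $\varphi X=pX\varphi$.
\end{itemize}
The filtered modules $D_{\rm st}$ form an algebraic family over $\Spec R[1/p]$ \cite[\S2]{Ki08}. The conditions above are open on the finite flat cover parametrizing the orderings. So the good locus is open.
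\end{Pt}

\begin{Lem}\label{exist}
For fixed $(D,\varphi,N)$ over an algebraically closed field of characteristic zero, with $\varphi$ cyclic, some Hodge flag is good.
\end{Lem}
\begin{Proof}
Choose an admissible $z$ and a basis $v_1,\dots,v_n$ adapted to $F_\bullet$, with $v_j\in D_{z_j}$. For each eigenvalue $\lambda$, choose a linear form $l_\lambda$ on $D_\lambda$ which is nonzero on the unique eigenline. Define $A\in\fn$ by $Av=l_{p\lambda}(v)\sum_{z_j=\lambda}v_j$ for $v\in D_{p\lambda}$. Take for $\Fil$ the image of the opposite coordinate flag under $1+\tau A$. Then (a) holds, and $\fn\oplus\fu$ consists of the $X$ such that $(1+\tau A)^{-1}X(1+\tau A)$ has zero diagonal.

If $\varphi X=pX\varphi$, then $XD_\lambda\subset D_{p\lambda}$, and this diagonal is $\tau\diag(XA-AX)+O(\tau^2)$. So (b) holds for general $\tau$, provided that $\diag(XA-AX)\neq0$ for every such $X\neq0$. Choose $\lambda$ with $XD_\lambda\neq0$ and $XD_{\lambda/p}=0$. For $z_j=\lambda$, the $j$-th diagonal entry of $XA-AX$ is $-l_{p\lambda}(Xv_j)$. These entries are not all zero, because the $\varphi$-stable space $XD_\lambda$ contains the eigenline of $D_{p\lambda}$.
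\end{Proof}

\begin{Prop}\label{good}
Let $x$ be a good closed point of $\Spec R[1/p]$. Then $M_x$ is free over $R_x$, possibly zero.
\end{Prop}
\begin{Proof}
We may enlarge $E$ so that $x$ and $z$ are rational. Let $D=D_{\rm st}(\rho_x)$ and let $\cD$ be the $(\varphi,\Gamma)$-module of $\rho_x$ over the Robba ring $\cR$. By Berger's dictionary \cite{Be08}, the flag $F_\bullet$ defines a triangulation $\cD_\bullet$. By (a), its parameters are $\delta_i=\id^{1-i}\unr(z_i)$, so that $\delta=\delta(\chi_z)$. Moreover
$$\Hom\big(\cR(\id^{-h}\unr(z_i)),\cD/\cD_{i-1}\big)=\Fil^h(D/F_{i-1})^{\varphi=z_i,N=0}.$$
Since $\varphi$ is cyclic, its $z_i$-eigenspace in $D/F_{i-1}$ is the line $F_i/F_{i-1}$. Hence
\begin{equation}\label{hom}
\dim\Hom(\cR(\delta_i),\cD/\cD_{i-1})=1,\qquad\Hom(\cR(\delta_i\id^{-1}),\cD/\cD_{i-1})=0.
\end{equation}

\emph{Step 1: the triangulation spreads out.} Let $y=(\rho_x,\delta')\in\Xtri$ with $\delta'_j=\delta_j$ for $j<i$. Suppose that $\cD_1\subset\dots\subset\cD_{i-1}$ extends over an affinoid neighbourhood of $y$, with the universal parameters and with projective quotient $\mathcal Q$, and that it induces the beginning of the triangulation at the points of the dense trianguline locus. This is vacuous for $i=1$.

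The cohomology of $\mathcal Q$ twisted by the inverse of the $i$-th universal character is a perfect complex in degrees $0,1,2$, compatible with base change \cite{KPX14}. Its fibres have $H^0\neq0$ on a dense set, hence at $y$. By (\ref{hom}), this shows that
\begin{equation}\label{companion}
\delta'_i\neq\delta_i\id^{-1}.
\end{equation}
Suppose $\delta'_i=\delta_i$. Then a minimal complex at $y$ has rank one in degree $0$. Its first differential vanishes on a dense set, hence identically, since $\Xtri$ is reduced. So the saturated embedding $\cR(\delta_i)\to\cD/\cD_{i-1}$ extends near $y$, and spans $H^0$ at all nearby points. After shrinking the neighbourhood it remains saturated: this is clear on one closed annulus, and follows on the others by Frobenius. So the hypothesis holds for $i+1$. By induction, (\ref{companion}) holds for every $i$, and the whole triangulation extends near $(\rho_x,\delta)$ if this point lies in $\Xtri$.

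\emph{Step 2: smoothness.} Suppose $(\rho_x,\delta)\in\Xtri$. Let $\mathscr T$ be the functor of lifts of $\rho_x$ to Artin $E$-algebras together with a lift of $\cD_\bullet$. Let $\mathcal B\subset\End(\cD)$ be the stabilizer of $\cD_\bullet$. By the Euler characteristic formula, the tangent space of $\mathscr T$ has dimension
$$n^2-h^0(\mathcal B)+h^1(\mathcal B)=n^2+n(n+1)/2+h^2(\mathcal B).$$
By Tate duality, $H^2(\mathcal B)$ is dual to a subspace of $\Fil^1(\End(D)/\fn)^{\varphi=p}$. Now $\Fil^1\End(D)=\fu$, and $p$ is not an eigenvalue of $\varphi$ on $\fn$, as $z$ is admissible. So this space is zero by (b).

By Step 1, the completion of $\Xtri$ at $(\rho_x,\delta)$ maps to $\mathscr T$, injectively on tangent spaces. Comparing dimensions, we see that $\Xtri$ is smooth at this point and that the map is bijective on tangent spaces. Since $\mathscr T$ commutes with fibre products along surjections, the map is surjective on points with values in Artin algebras.

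\emph{Step 3: classicality.} Let $v\in\Pi^{N_0T_0}$ be a generalized eigenvector for $(x,\chi_z)$. It is killed by the upper triangular Lie algebra. Let $X_{-\alpha}$ be a root vector for the opposite of the $i$-th simple root $\alpha$. Then $X_{-\alpha}v$ is fixed by $N_0$, and is a generalized eigenvector for $(x,\chi_z\alpha^{-1})$. The parameter $\delta(\chi_z\alpha^{-1})$ begins with $\delta_1,\dots,\delta_{i-1},\delta_i\id^{-1}$. So $X_{-\alpha}v=0$ by (P4) and (\ref{companion}). Thus $v$ is killed by $\mathfrak{gl}_n$, that is, $v$ is smooth. Since the $U_t$ are invertible on the finite dimensional space which they generate from $v$, the Iwahori decomposition shows that $v$ is fixed by $I$. Dually, the $T_0$-coinvariants of the completed stalk of $\cJ$ at $(x,\chi_z)$ are $e_z\widehat{M(V)}_x$.

\emph{Step 4.} If this stalk is zero, then $M_x=0$ by \ref{kato}. Otherwise, by (P4) and Step 2, it is free over the completed local ring of the product of $\Xtri$ and the polydisc. Let $B'$ be the quotient of this ring on which $\chi|_{T_0}=1$. Then $e_z\widehat{M(V)}_x$ is nonzero and free over $B'$.

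Let $B$ be the completion at $(x,z)$ of the finite free $R[1/p]$-algebra parametrizing the orderings of the roots of (\ref{poly}). Both $B$ and $B'$ are quotients of the completion of $R_\infty[1/p][z_1,\dots,z_n]$. By (P1) the action on $e_z\widehat{M(V)}_x$ factors through $B$, so $B'$ is a quotient of $B$.

Conversely, over an Artin quotient of $B$ the operator $\varphi$ is cyclic and its characteristic polynomial is factored. This determines a flag of direct summands lifting $F_\bullet$, which is stable under $\varphi$ and $N$ and satisfies (a). It defines a point of $\mathscr T$ with parameters $\id^{1-i}\unr(z_i)$, cf. \cite[\S2]{BC09}. By Step 2, this point factors through $B'$. Hence $B=B'$, and $e_z\widehat{M(V)}_x$ is free over $\widehat R_x$. We conclude by \ref{kato}.
\end{Proof}

\subsection{Freeness in characteristic zero}

\begin{Prop}\label{generic}
The module $M[1/p]$ is locally free over $R[1/p]$.
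\end{Prop}
\begin{Proof}
Let $x$ be a closed point. The completion $\widehat R_x$ is a power series ring over the semistable lifting ring of $\rho_x$. By \cite[\S3]{Ki08}, after adjoining variables for a basis of $D_{\rm st}$ and extending the residue field to an algebraic closure, it becomes $B=B_0[[y_1,\dots,y_d]]$. Here $B_0$ is a completed local ring of the scheme of pairs $(\varphi,N)$, and the $y_i$ include local coordinates on the variety of Hodge flags. The ring $B_0$ is reduced because $R$ is. It suffices to show that $M_B=M\otimes_RB$ is free.

Let $\eta$ be the generic point of the closed fibre of $\Spec B\to\Spec B_0$. By \ref{exist} it maps to the good locus, on which $M$ is locally free by \ref{good}. Every prime of the form $\mathfrak q[[y]]$, with $\mathfrak q\in\Spec B_0$, specializes to $\eta$. In particular, if $M_B$ vanishes at $\eta$, then it vanishes at all generic points and is zero. Otherwise it has rank one on every component, by (P2).

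Let $U\subset\Spec B$ be the open set where $M_B$ is invertible. It contains all the $\mathfrak q[[y]]$. It also contains the generic fibres over $B_0$, because these are regular and $M_B$ is MCM. So its complement has codimension at least $2$. The equation $\langle m,m\rangle=1$ defines a finite étale double cover $\cT\to U$. We show that it has a section.

Let $B_1$ be the normalization of an irreducible component of $B_0$. By the theorem of Ramanujam-Samuel \cite[21.14.1]{EGA}, a Weil divisor on $\Spec B_1[[y]]$ which is principal at the generic point of the closed fibre is principal. So the reflexive hull of the pullback of $M_B$ has a generator $m$. The function $\langle m,m\rangle$ is invertible in codimension one, so it is a unit, and hence a square. Thus $\cT$ has two sections over the preimage of $U$ in $\Spec B_1[[y]]$.

There is a single point of $\Spec B_1[[y]]$ above $\eta$, and it has the same residue field. We fix one of the two points of $\cT$ above $\eta$ and choose, for each $B_1$, the section through it. For two components, every irreducible component of $\Spec(B_1\otimes_{B_0}B_1')[[y]]$ contains the point above $\eta$. So the two sections agree on the whole preimage of $U$. Sections of étale schemes descend along finite surjections \cite[IX.3]{SGA1}, and we obtain a generator of $M_B|_U$. As $M_B$ and $B$ are Cohen-Macaulay, it extends to a basis of $M_B$.
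\end{Proof}

\subsection{Contraction onto the crystalline locus}

\begin{Pt}\label{contract}
We now prove Theorem \ref{free}. We may extend scalars to a power series ring over $R$, and so assume by \ref{model} that
$$R=R_0[[y]]=\Lambda[[\nu]]/(Ng_a-g_aN'),$$
where $\Lambda$ is a power series ring over $\cO$. The equations are linear and homogeneous in $\nu$. Let $\fX=(\Spf R)^{\rm rig}$ and let $\mathbb D$ be the closed unit disc. Then $(\nu,\tau)\mapsto\tau\nu$ defines a morphism
$$H:\fX\times\mathbb D\longrightarrow\fX,$$
which is the identity at $\tau=1$ and the retraction onto $(\Spf\Lambda)^{\rm rig}$ at $\tau=0$. In particular $\Spec R[1/p]$ is connected. So $M[1/p]$ is invertible, by \ref{generic} and (P2).

The ring $\Lambda[1/p]$ is factorial. As $p$ is odd, each of its units is a constant times a square. So the restriction of $M[1/p]$ to $\nu=0$ has a generator whose self-pairing is some $\gamma\in E^\times$. Let $\cT$ be the $\mu_2$-torsor on $\Spec R[1/p]$ defined by $\langle m,m\rangle=\gamma$. It is trivial along $\nu=0$.

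By homotopy invariance for coefficients prime to $p$ \cite[Th. 6.0.2]{JP96}, the map $H^1(\fX,\mu_2)\to H^1(\fX\times\mathbb D,\mu_2)$ is bijective. So the restrictions of $H^*\cT$ to $\tau=0$ and $\tau=1$ are isomorphic, and $\cT^{\rm rig}$ is trivial. Now $\cT$ is the generic fibre of a finite $R$-scheme, and the rigid space attached to each of its irreducible components is connected \cite[7.3.5]{J95}. Hence $\cT$ is disconnected as well. We obtain a generator $m$ of $M[1/p]$ with $\langle m,m\rangle=\gamma$.

Let $\fp$ be a minimal prime of $R/\varpi$. Since $R/\varpi$ is reduced, $R_\fp$ is a discrete valuation ring with uniformizer $\varpi$. The module $M_\fp$ is free of rank one, with a perfect pairing. So $m$ is $\varpi^k$ times a generator, where $2k$ is the valuation of $\gamma$. This integer does not depend on $\fp$. Therefore $\varpi^{-k}m$ generates $M$ at every prime of height one. Since $M$ and $R$ are Cohen-Macaulay, $M=R\,\varpi^{-k}m$. \hfill$\square$
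\end{Pt}

\section{The Hecke module}

We keep the assumptions \ref{axioms} and the presentation $R=R_0[[y]]$, which does not affect $\pi$. We put $\overline R=R/\varpi$ and identify $M(\sigma_\emptyset)$ with $\overline R$.

\subsection{Serre weights}

\begin{Prop}\label{serre}
\begin{enumerate}
\item The weight $\sigma_J$ occurs exactly $d_J$ times in $V/\varpi$. For any other constituent $\sigma$, one has $M(\sigma)=0$.
\item The map $\alpha_J:\overline R\to M(\sigma_J)$ is surjective and nonzero.
\end{enumerate}
\end{Prop}
\begin{Proof}
Let $\fp$ be a minimal prime of $\overline R$. It lies over a generic point of $Y_{0,\bbF}$, of some type $L$. Modulo $\fp$, the matrix $N'$ is strictly lower triangular, and its subdiagonal entry $m_i$ is nonzero exactly for $i\in L$. Conjugation by the diagonal torus degenerates it to its subdiagonal part. So its Jordan type dominates the partition given by $W_L$. The same then holds over the fraction field of $R_\fp$, where $N'$ is conjugate to $N$. Multinomial coefficients decrease along the dominance order, so (P2) gives
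$${\rm length}\ M(V/\varpi)_\fp\leq n!/|W_L|.$$
If $J\cap L=\emptyset$, then $t_J$ is invertible at $\fp$, and $M(\sigma_J)_\fp$ has length one by \ref{change}. By \ref{weights} and (\ref{count}), these weights already contribute $n!/|W_L|$ to the length. So they occur exactly $d_J$ times in $V/\varpi$, and $M(\sigma)_\fp=0$ for every other constituent $\sigma$. The type $L=\emptyset$ occurs, and an MCM module which vanishes at all generic points is zero. This proves 1, and shows that $M(\sigma_J)\neq0$.

We have also seen that $t_J$ is invertible at all generic points of the support of $M(\sigma_J)$. So it is a nonzerodivisor on this module. It follows that $\beta_J:M(\sigma_J)\to\overline R$ is injective, and that $\Ann(t_J)$ kills $M(\sigma_J)$. By \ref{link},
$$\beta_J(M(\sigma_J))\subset\Ann(\Ann(t_J))=t_J\overline R=\beta_J(\alpha_J(\overline R)).$$
Hence $\alpha_J$ is surjective.
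\end{Proof}

\subsection{Comparison with $\cK_\theta$}

\begin{Th}\label{main}
The three assertions of the theorem of the introduction hold for $\pi=(M_\infty/\fm)^\vee$.
\end{Th}
\begin{Proof}
Assertion 3 follows from \ref{serre} by reduction modulo $\fm$.

A nonzero $\cH$-submodule of $\pi^I$ contains an eigenvector $v$ for the finite Hecke algebra, since the simple modules of the latter in characteristic $p$ are characters. The kernel of the associated map $V/\varpi\to\pi$ has $I$-invariants of dimension $n!-1$. By \ref{weights} and \ref{serre}, its image $\sigma$ has at most one constituent of the form $\sigma_J$. But every irreducible subrepresentation of $\sigma$ has this form by assertion 3, and so does every irreducible quotient, being generated by an $I$-fixed vector. Hence $\sigma=\sigma_J$ for some $J$.

By \ref{serre}, the composite of $\alpha_J$ with the induced map $\ind_K^G\sigma_J\to\pi$ is nonzero. So it is injective on $\sigma_\emptyset$. By \ref{change}, it sends the line $\sigma_\emptyset^I$ into $v\cH$. This proves assertion 2.

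In particular, $e$ kills no nonzero submodule of $\pi^I$. Dually, $M(V)/\fm$ is generated over $\cH$ by the line $M(\St)/\fm$. The center acts by $\theta$, by (P1). We obtain a surjection
$$\cK_\theta\longrightarrow M(V)/\fm=(\pi^I)^\vee.$$
Its source has dimension $n!$ by \ref{rank}. Its target has dimension at least $n!$, since $M(V/\varpi)$ has generic rank $\sum_Jd_J=n!$ along $\nu=0$. So it is an isomorphism, and \ref{rank} gives the rest of assertion 1.
\end{Proof}

\section{Automorphic forms on definite unitary groups}

\subsection{The global setting}

\begin{Pt}\label{global}
Let $F/F^+$ be a CM extension which is unramified at all finite places. Assume that $p$ is unramified in $F$ and that the places of $F^+$ above $p$ split in $F$. Fix such a place $v$ with $F^+_v=\Qp$, and a place $\tilde v$ of $F$ above it. Let $\mathbf U$ be the definite unitary group over $\cO_{F^+}$ defined by ${}^t\overline\gamma\gamma=1$, so that $\mathbf U(F_v^+)=G$. Let $U^v$ be the product of its groups of integral points at the other finite places. They are hyperspecial. Let $\mathcal S$ be the space of smooth functions
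$$\mathbf U(F^+)\backslash\mathbf U(\mathbb A_{F^+}^\infty)/U^v\longrightarrow\bbF.$$
Consider a system of eigenvalues in $\mathcal S^K$ for the Hecke operators at the split places prime to $p$. Let $\overline r$ be its Galois representation, normalized as in \cite[\S3.4]{CHT08}. We assume that it is absolutely irreducible, and that the image of ${\rm Gal}(\overline F/F^+(\zeta_p))$ is big in the sense of \cite[2.5.1]{CHT08}. Let $\pi(\overline r)\subset\mathcal S$ be the eigenspace, and let $\rb$ be the restriction of $\overline r$ at $\tilde v$.

Every cyclic $\rb$ arises in this way, by the globalization of \cite[App. A]{EG14} and \cite[\S2]{CEG16}, because it has a Fontaine-Laffaille, hence potentially diagonalizable, lift of weights $0,\dots,n-1$.
\end{Pt}

\subsection{Patching}

The theorem of the introduction follows from \ref{main} and the next proposition. Apart from (P3), it is a recollection of known results.

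\begin{Prop}
If $\rb$ is cyclic, there is a module $M_\infty$ satisfying \ref{axioms} with $(M_\infty/\fm)^\vee=\pi(\overline r)$.
\end{Prop}
\begin{Proof}
We use the construction of \cite[\S2]{CEG16}, with the Taylor-Wiles primes of \cite{CHT08}. At the other places above $p$ we impose the crystalline condition of weights $0,\dots,n-1$, whose lifting rings are formally smooth. No auxiliary level is needed: since $[F(\zeta_p):F]=p-1>n$, the finite subgroups of $\mathbf U(F^+)$ have order prime to $p$. We obtain $M_\infty$ and a power series ring $S_\infty\to R_\infty$ with $\dim S_\infty=\dim R$, such that $M_\infty$ is finite projective over $S_\infty[[K]]$.

(P1) The modules $M(V)$ and $M(\sigma)$ are finite free over $S_\infty$ and $S_\infty/\varpi$ respectively. At Iwahori level at $v$, the Galois representations of automorphic forms are semistable, and $\varphi$ has the Hecke polynomial as characteristic polynomial \cite{Ca14}. These identities hold on the $\cO$-free spaces of forms at each Taylor-Wiles level, and pass to the limit.

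(P2) The support of $M(V)$ is nonempty. Each of its components is finite and surjective over $\Spec S_\infty$, so it contains the point $x$ of an automorphic representation. This representation has multiplicity one \cite{La11}, and its component at $v$ is generic. So $R[1/p]$ is regular at $x$, cf. \cite[\S1.2]{A16}, and $M(\St)$ and $M(V)$ are free there. By \cite{Ca14}, the component at $v$ is induced from twists of Steinberg representations of the groups $GL_{n_i}$, where the $n_i$ are the sizes of the Jordan blocks of $N$ at $x$. So the two ranks are $1$ and $n!/\prod n_i!$. Finally, the $n_i$ are also the generic sizes on the component, because the scheme of pairs $(\varphi,N)$ is smooth at $x$ and all its strata of constant Jordan type have pure dimension $n^2$.

(P3) Complex conjugation defines an automorphism $\iota$ of $\mathbf U$, which is $\gamma\mapsto{}^t\gamma^{-1}$ at the split places. The twist of $\St$ by $\iota$ is isomorphic to the dual of $\St$. At a Taylor-Wiles place, the level is defined by a congruence condition on the last row. Let $w$ be the adele equal to $\diag(1,\dots,1,\varpi_q^{-1})$ at each such place $q$, for a uniformizer $\varpi_q$, and to $1$ elsewhere. Then $\gamma\mapsto w^{-1}\iota(\gamma)^{-1}w$ is an anti-automorphism which preserves the level and fixes the diagonal matrices at split places. Hence
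$$(f,f')\longmapsto\int\big\langle f(\gamma),f'(\iota(\gamma)w)\big\rangle\,d\gamma$$
is a perfect pairing on the forms with coefficients in $\St$, for which all the Hecke and diamond operators used in the construction are self-adjoint. It therefore induces a perfect pairing on the localized space, which we may view as bilinear over the group ring of the diamond operators.

It follows that, for every open ideal $\mathfrak a\subset S_\infty$, the module $M(\St)/\mathfrak a$ carries a perfect $S_\infty/\mathfrak a$-bilinear pairing for which $R_\infty$ is self-adjoint. These pairings form an inverse system of nonempty finite sets. So $M(\St)\simeq\Hom_{S_\infty}(M(\St),S_\infty)$ as $R$-modules. By local duality, the right hand side is the Matlis dual of the top local cohomology of $M(\St)$. As $R$ is Gorenstein by \ref{model}, it is also $\Hom_R(M(\St),R)$.

(P4) This is proved in \cite[\S3]{BHS17a} and \cite[\S3]{BHS17b}; see \cite[\S4.1]{Di19} for the version at a single place above $p$.
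\end{Proof}

\end{document}
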